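\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\title{Normal subgroups and pseudo-Anosov dilatations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}

\newcommand{\N}{\mathcal{N}}
\newcommand{\R}{\mathbb{R}}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\Brun}{Brun}

\begin{document}
\maketitle

\begin{abstract}
We determine, up to universal multiplicative constants, the least entropy of a pseudo-Anosov element in every nontrivial proper normal subgroup of the mapping class group of a closed surface of genus at least $3$. It is the logarithm of the size of the smallest pair of intersecting curves whose Dehn twists agree modulo the subgroup. The main step is that the normal closure of a pseudo-Anosov mapping class contains a nontrivial element supported on a subsurface whose genus is polynomially bounded in terms of the dilatation alone. It follows that, for each $\Lambda$, a single nontrivial mapping class lies in the normal closure of every pseudo-Anosov mapping class of dilatation at most $\Lambda$, in all large genera. We also prove the conjecture of Farb--Leininger--Margalit that Brunnian dilatations grow exponentially with the number of punctures: in genus $g$ with $p$ punctures, the least entropy is comparable to $p+\log(g+1)$.
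\end{abstract}

\section{Introduction}

Let $S=S_g$ be a closed oriented surface of genus $g\geq 2$, with mapping class group $\Mod(S)$. A pseudo-Anosov element $f\in\Mod(S)$ stretches a measured foliation by a factor $\lambda(f)>1$, its \emph{dilatation}, and $\log\lambda(f)$ is its topological entropy \cite{Th,FM}. If a subgroup $H<\Mod(S)$ contains pseudo-Anosov elements, we denote the least of their entropies by $L(H)$. The notation $F\asymp G$ means that $F/G$ lies between two positive universal constants.

Penner \cite{Pe} showed that $L(\Mod(S_g))\asymp 1/g$. Farb--Leininger--Margalit \cite{FLM} discovered that certain normal subgroups behave quite differently. For the $k$th term $\N_k(S_g)$ of the Johnson filtration, they bounded $L(\N_k(S_g))$ above and below independently of $g$, with the lower bound tending to infinity with $k$. They proposed this as an instance of a principle: algebraic constraints on a mapping class force its dynamics to be complicated. Their proof uses a special feature of the Johnson filtration, namely that it is compatible with collapsing handles. Our purpose is to identify what governs $L(N)$ for an arbitrary normal subgroup $N$.

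\paragraph{Normal subgroups.}
Write $T_c$ for the Dehn twist about a curve $c$, and $i(c,d)$ for geometric intersection number. When $i(c,d)>0$, we define the \emph{size} of the pair $(c,d)$ to be the least integer $n\geq 2$ such that
\begin{itemize}
\item $i(c,d)\leq n$, and
\item $c\cup d$ lies in a subsurface of genus at most $n$ with at most one boundary component.
\end{itemize}
For a normal subgroup $N$, let $\sigma(N)$ be the least size of a pair with $T_cT_d^{-1}\in N$. Such pairs exist whenever $N$ is nontrivial and $g\geq3$; see \S\ref{section:twists}.

\begin{theorem}\label{theorem:main}
Let $g\geq 3$. Every nontrivial proper normal subgroup $N$ of $\Mod(S_g)$ satisfies
\[ \frac{1}{350}\log\sigma(N)\;\leq\; L(N)\;\leq\; 80\log\sigma(N). \]
\end{theorem}

The constants are crude, but they depend on neither $g$ nor $N$. Thus $L(N)$, which is defined using homeomorphisms that mix the whole surface, is determined up to a bounded factor by the simplest local relation $T_c=T_d$ in the quotient $\Mod(S_g)/N$.

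\paragraph{Normal closures.}
The lower bound comes from the following statement about a single mapping class.

\begin{theorem}\label{theorem:local}
Let $g\geq2$ and let $f\in\Mod(S_g)$ be pseudo-Anosov. The normal closure of $f$ contains $T_cT_d^{-1}$ for some pair of intersecting curves of size at most $\max\{\lambda(f),10\}^{50}$.
\end{theorem}

It is shown in \cite[Proposition 2.7]{FLM} that some curve $c$ has $i(c,f(c))$ bounded in terms of $\lambda(f)$. The difficulty is to bound the genus, since the complement of $c\cup f(c)$ may have several very large components. We move into one of these components, find a new curve there, and repeat. A comparison of lengths at the successive steps keeps the intersection numbers from growing during this descent.

Let $\Sigma_n$ be the surface of genus $n$ with one boundary component. For $g>n$ there is an inclusion $\Mod(\Sigma_n)\to\Mod(S_g)$, well defined up to conjugation. We may therefore ask whether a given element of $\Mod(\Sigma_n)$ lies in a given normal subgroup of $\Mod(S_g)$.

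\begin{theorem}\label{theorem:universal}
For each $\Lambda$ there are an integer $n$ and a nontrivial $h\in\Mod(\Sigma_n)$ such that $h$ lies in the normal closure of every pseudo-Anosov $f\in\Mod(S_g)$ with $g>n$ and $\lambda(f)\leq\Lambda$.

Conversely, for each nontrivial $h\in\Mod(\Sigma_n)$ there is a $\Lambda$ such that, for every $g>n+1$, the normal closure of $h$ in $\Mod(S_g)$ contains a pseudo-Anosov element of dilatation at most $\Lambda$.
\end{theorem}

So for a sequence of nontrivial normal subgroups $N_g\lhd\Mod(S_g)$, the numbers $L(N_g)$ stay bounded as $g\to\infty$ if and only if one nontrivial mapping class belongs to $N_g$ for all large $g$. No relation between the groups $N_g$ is assumed.

Theorem~\ref{theorem:local} also has a consequence for rigidity. Brendle--Margalit \cite[Theorem 1.1]{BM} proved that if a normal subgroup contains a nontrivial pure element supported on a copy of $\Sigma_n$ with $3n<g$, then each of its automorphisms is induced by a homeomorphism of $S_g$. By Theorem~\ref{theorem:local}, this applies to any normal subgroup containing a pseudo-Anosov element $f$ with $3\max\{\lambda(f),10\}^{50}<g$.

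\paragraph{Brunnian subgroups.}
Let $S_{g,p}$ be the surface of genus $g$ with $p$ punctures. The \emph{Brunnian subgroup} $\Brun(S_{g,p})$ consists of the mapping classes that fix each puncture and die when any one puncture is filled in. Farb--Leininger--Margalit proved that $L(\Brun(S_{g,p}))>\log(p/4)$ and conjectured a lower bound that is linear in $p$ and independent of $g$ \cite[Theorem 1.8 and Conjecture 6.2]{FLM}. We establish this linear growth and find the dependence on $g$ as well.

\begin{theorem}\label{theorem:brunnian}
For $g\geq0$ and $p\geq6$,
\[ (p-5)\log 2\;<\;L(\Brun(S_{g,p}))\;<\;p\log 16+2\log(g+1). \]
Moreover, $L(\Brun(S_{g,p}))\asymp p+\log(g+1)$.
\end{theorem}

The lower bound rests on an estimate for intersection numbers that is sharp to within a factor of $2$.

\begin{proposition}\label{proposition:cube}
Let $c$ and $d$ be curves in $S_{g,p}$ with $i(c,d)>0$. Suppose there are $k$ punctures such that, after any one of them is filled in, $c$ and $d$ can be made disjoint. Then $i(c,d)\geq 2^{k-3}$.
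\end{proposition}

\paragraph{Related results in the literature.}
The closest predecessor of Theorems~\ref{theorem:main}--\ref{theorem:universal}, apart from \cite{FLM}, is a theorem of Lanier--Margalit \cite{LM}, which we use: a pseudo-Anosov element of a proper normal subgroup of $\Mod(S_g)$ has dilatation greater than $\sqrt2$. This gives the first part of Theorem~\ref{theorem:universal} for $\Lambda=\sqrt2$, with $h$ a Dehn twist. Bounds for particular subgroups were obtained by Agol--Leininger--Margalit \cite{ALM} for congruence subgroups, by Malestein--Putman \cite{MP} for the Johnson filtration, by Dowdall \cite{Do} for point-pushing subgroups, and by Loving \cite{Lo} for pure surface braid groups. Church--Putman \cite{CP} showed that each term of the Johnson filtration is generated by elements supported in bounded genus. Whittlesey \cite{Wh} showed that every nontrivial element of $\Brun(S_{0,p})$ is pseudo-Anosov when $p\geq5$.

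\section{Normal closures}

A \emph{curve} is an essential simple closed curve or its isotopy class. Curves are taken in minimal position. We refer to \cite{FM} for the bigon criterion, the change of coordinates principle, and the basic properties of Dehn twists.

\subsection{Twists and geometric intersection numbers}\label{section:twists}

Let $N$ be a normal subgroup of $\Mod(S)$. We have two ways to produce relations between twists in the quotient. First,
\begin{equation}\label{equation:commutator}
f\in N\quad\Longrightarrow\quad T_cT_{f(c)}^{-1}=[T_c,f]\in N.
\end{equation}
Second, conjugating the relation $T_c=T_d$ by $T_e$ gives
\begin{equation}\label{equation:move}
T_cT_d^{-1}\in N\ \text{ and }\ i(d,e)=0\quad\Longrightarrow\quad T_cT_{T_e(c)}^{-1}\in N.
\end{equation}
Here $i(c,T_e(c))=i(c,e)^2$. If $c\neq d$, we can always choose $e$ with $i(d,e)=0$ and $i(c,e)>0$. For $g\geq3$ every nontrivial mapping class moves a curve, so $\sigma(N)$ is finite when $N$ is nontrivial.

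The next lemma is how we bound the size of a pair.

\begin{lemma}\label{lemma:enclose}
Suppose $i(c,d)=m>0$ and $q\geq0$. If every component $D$ of $S-(c\cup d)$, with at most one exception, has $-\chi(D)\leq q$, then $(c,d)$ has size at most $1+m+(m+2)q$.
\end{lemma}

\begin{proof}
A regular neighborhood of $c\cup d$ is connected and has Euler characteristic $-m$, so it has at most $m+2$ boundary components. Adding the nonexceptional components gives a connected subsurface $U$ with $-\chi(U)\leq m+(m+2)q$. If $U=S$ we are done. Otherwise $S-U$ is connected. Say $U$ has genus $h$ and $r$ boundary components. Joining these by $r-1$ disjoint bands in $S-U$ gives a subsurface with one boundary component and genus $h+r-1\leq 1-\chi(U)$.
\end{proof}

We first treat the case where some curve is disjoint from its image; compare \cite{LM}.

\begin{lemma}\label{lemma:disjoint}
If $f\in N$ and there is a curve $c$ with $f(c)\neq c$ and $i(c,f(c))=0$, then $\sigma(N)\leq4$.
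\end{lemma}

\begin{proof}
Suppose $c$ separates, and let $V$ be the side of $c$ that does not contain $f(c)$. The side of $f(c)$ containing $V$ has greater genus than $V$. Hence $f(V)$ is the other side, and is disjoint from $V$. Replacing $c$ by a curve in $V$, we may therefore assume that $c$ is nonseparating. Put $d=f(c)$.

If $c\cup d$ does not separate, choose $e$ disjoint from $d$ with $i(c,e)=1$. Otherwise $c\cup d$ cuts $S$ into two pieces of positive genus. Choose a nonseparating arc with endpoints on $c$ in each piece, and join the two arcs to form a curve $e$. It is disjoint from $d$, and $i(c,e)=2$.

In both cases $S-(c\cup e)$ is connected, so $(c,e)$ has size at most $3$ by Lemma~\ref{lemma:enclose}. The pair $(c,T_e(c))$ then has size at most $4$, and we conclude by (\ref{equation:commutator}) and (\ref{equation:move}).
\end{proof}

\subsection{Complementary regions of geodesics}

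Fix a hyperbolic metric on $S$, represent curves by geodesics, and write $\ell$ for length. For an open set $D\subset S$, let $s(D)$ be the infimum of the lengths of loops in $D$ that are not null-homotopic in $S$. If there are no such loops, put $s(D)=\infty$. A \emph{web} is a connected union of finitely many, and at least two, simple closed geodesics.

\begin{lemma}\label{lemma:region}
Let $G$ be a web and $D$ a component of $S-G$. Then $\pi_1(D)\to\pi_1(S)$ is injective. If $D$ is not a disk, then $s(D)\leq2\ell(G)$, and $s(D)$ is the length of a simple closed geodesic contained in $D$.
\end{lemma}

\begin{proof}
A component $\tilde D$ of the preimage of $D$ in the hyperbolic plane is an intersection of half-planes. It is therefore convex, which gives injectivity. The metric completion $\bar D$ is a compact surface whose boundary has length at most $2\ell(G)$. If $D$ is not a disk, its boundary curves are essential, so $s(D)\leq2\ell(G)$.

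The axis of a nontrivial deck transformation preserving $\tilde D$ lies in the closure of $\tilde D$, by convexity. So it crosses no lift of a curve of $G$. Nor can it equal such a lift, since each lift is crossed by another. Thus the geodesic representative of an essential loop in $D$ lies in $D$. A shortest such geodesic is simple, since a self-intersection would give a shorter essential loop in $D$.
\end{proof}

The following estimates involve only ratios of lengths. This is important, since we will have no control on the lengths themselves.

\begin{lemma}\label{lemma:count}
\begin{enumerate}
\item If $a$ and $b$ are simple closed geodesics in an open set $D$, then $i(a,b)\leq 9\,\ell(a)\ell(b)/s(D)^2$.
\item Let $G\subset G'$ be webs, and let $D$ be a component of $S-G$ that is not a disk. If $D-G'$ is a union of disks, then $-\chi(D)\leq162\,\ell(G')^2/s(D)^2$.
\end{enumerate}
\end{lemma}

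\begin{proof}
Put $s=s(D)$. For the first statement, assume $a\neq b$. Divide $a$ into at most $3\ell(a)/s$ arcs of length less than $s/2$, and similarly for $b$. If an arc of $a$ met an arc of $b$ twice, we would get a loop in $D$ of length less than $s$. This loop would lift to a geodesic bigon in the hyperbolic plane, which is impossible.

For the second statement, let $\Gamma\subset\bar D$ be the union of $\partial\bar D$ and $G'\cap D$. It is the $1$-skeleton of a cell structure on $\bar D$, so it is connected and carries $\pi_1(\bar D)$. Also $s\leq\ell(\Gamma)\leq2\ell(G')$. There is a closed path that traverses each edge of $\Gamma$ twice. Marking points along it at intervals of at most $s/4$, we obtain
\[ m\leq\lceil 8\ell(\Gamma)/s\rceil\leq18\,\ell(G')/s \]
marked points, and every point of $\Gamma$ is within $s/8$ of one of them in the path metric of $\Gamma$. Choose a shortest path in $\Gamma$ between each two marked points. This defines a map from the complete graph on $m$ vertices to $\bar D$.

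Cut any loop in $\Gamma$ into pieces of length at most $s/8$, and join the cut points to nearest marked points. The loop is then homotopic to a concatenation of paths of length at most $3s/8$ between marked points. Each of these is homotopic in $\bar D$ to the chosen path with the same endpoints, or to a constant path, since the two together form a loop of length less than $s$. So the complete graph carries $\pi_1(\bar D)$, and $1-\chi(D)\leq m^2/2$.
\end{proof}

\subsection{Proof of the lower bound}

\begin{proof}[Proof of Theorem~\ref{theorem:local}]
Put $M=\max\{\lambda(f),10\}^2$. We must find a pair of size at most $M^{25}$. Since $f$ fixes no curve, Lemma~\ref{lemma:disjoint} lets us assume that
\begin{equation}\label{equation:cross}
i(c,f(c))>0\quad\text{for every curve }c.
\end{equation}
By (\ref{equation:commutator}), it is enough to bound the size of one pair $(c,f(c))$.

The pseudo-Anosov representative of $f$ is $\lambda(f)^2$-quasiconformal for the conformal structure defined by its foliations. Give $S$ the hyperbolic metric in this conformal class. Wolpert \cite{Wo} showed that a $K$-quasiconformal map multiplies the lengths of geodesic representatives by at most $K$. Hence
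\[ \ell(f^{\pm1}(c))\leq M\ell(c)\quad\text{for every curve }c. \]

Consider pairs $(c,D)$, where $c$ is a curve and $D$ is a component of the complement of the web $c\cup f(c)$. Call $(c,D)$ \emph{balanced} if $\ell(c)\leq M^2s(D)$, and \emph{large} if $-\chi(D)>M^{12}$.

Let $c_0$ be a shortest curve in $S$. Every pair $(c_0,D)$ is balanced, and $i(c_0,f(c_0))\leq9M$ by Lemma~\ref{lemma:count}(1). If none of these pairs is large, Lemma~\ref{lemma:enclose} finishes the proof. Otherwise, among all large balanced pairs, choose $(c,D)$ with $-\chi(D)$ least. Put $s=s(D)$.

\medskip
\noindent\textbf{Step 1: a new curve inside $D$.}
For $0\leq j\leq3$ define
\[ G_j=f(c)\cup c\cup\dots\cup f^{-j}(c),\qquad D_j=D-G_j,\qquad s_j=s(D_j). \]
Each $G_j$ is a web by (\ref{equation:cross}), and $D_0=D$. Since $(c,D)$ is balanced,
\[ \ell(G_3)\leq 2M^3\ell(c)\leq2M^5s. \]
If $D_3$ were a union of disks, Lemma~\ref{lemma:count}(2) would give $-\chi(D)\leq648M^{10}<M^{12}$. So $D_3$ has a component that is not a disk, and Lemma~\ref{lemma:region} gives
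\[ s=s_0\leq s_1\leq s_2\leq s_3\leq4M^5s<M^6s. \]
Therefore $s_{j+1}\leq M^2s_j$ for some $j\in\{0,1,2\}$. Let $a$ be a simple closed geodesic in $D_{j+1}$ of length $s_{j+1}$.

As $a$ is disjoint from $G_{j+1}$, the geodesic $f(a)$ is disjoint from $G_j$. It also meets $a$, by (\ref{equation:cross}), so it lies in $D$. Thus $a\cup f(a)\subset D_j$, and Lemma~\ref{lemma:count}(1) gives
\begin{equation}\label{equation:ia}
i(a,f(a))\leq 9\cdot4M^5\cdot4M^6\leq2M^{12}.
\end{equation}

\medskip
\noindent\textbf{Step 2: the complement of $a\cup f(a)$.}
The set $S-D_j$ is the union of the web $G_j$ and the components of $S-G_0$ other than $D$, so it is connected. It therefore lies in a single component $D^*$ of $S-(a\cup f(a))$.

Let $D'$ be any other component. Then $D'\subset D_j$, so
\[ \ell(a)=s_{j+1}\leq M^2s_j\leq M^2s(D'), \]
and $(a,D')$ is balanced.

We claim that $-\chi(D')<-\chi(D)$. This is clear if $D'$ is a disk. Otherwise, let $R$ be a regular neighborhood of $a\cup f(a)$ together with its complementary disks. The component $D^*$ contains $c$, so it is not a disk, and hence $R\subset D$. Also $\chi(R)<0$. Now $R$ and a slightly shrunken copy of $D'$ are disjoint subsurfaces of $D$ with essential boundaries. Hence $\chi(D)\leq\chi(R)+\chi(D')$, proving the claim.

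By the choice of $(c,D)$, the pair $(a,D')$ is not large. So every component of $S-(a\cup f(a))$ other than $D^*$ has $-\chi\leq M^{12}$. By (\ref{equation:ia}) and Lemma~\ref{lemma:enclose}, the size of $(a,f(a))$ is at most
\[ 1+2M^{12}+(2M^{12}+2)M^{12}\leq M^{25}.\qedhere \]
\end{proof}

Now let $N$ be a proper normal subgroup and let $f\in N$ be pseudo-Anosov. By \cite{LM} we have $\lambda(f)>\sqrt2$, so $\max\{\lambda(f),10\}\leq\lambda(f)^7$. Theorem~\ref{theorem:local} gives $\sigma(N)\leq\lambda(f)^{350}$, which is the lower bound in Theorem~\ref{theorem:main}.

\section{Examples with small dilatation}

The upper bound in Theorem~\ref{theorem:main} is the following statement.

\begin{proposition}\label{proposition:upper}
If $(c,d)$ is a pair of size $n$ in $S_g$, then the normal closure $N$ of $T_cT_d^{-1}$ contains a pseudo-Anosov element of dilatation at most $n^{80}$.
\end{proposition}

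As in \cite[\S2.3]{FLM}, we apply Thurston's construction to curves that are spread along the surface and meet only their neighbors. For a multicurve $X$, let $T_X$ be the product of the twists about its components. For multicurves $X$ and $Y$, let $\|X,Y\|$ be the operator norm of the matrix of intersection numbers of their components. It is at most the largest row or column sum of this matrix.

Suppose $X\cup Y$ fills, and put $t=\|X,Y\|$. Thurston \cite[\S6]{Th} gives a homomorphism $\langle T_X,T_Y\rangle\to\PSL_2(\R)$ with
\begin{equation}\label{equation:thurston}
T_X\mapsto\begin{pmatrix}1&t\\0&1\end{pmatrix},\qquad T_Y\mapsto\begin{pmatrix}1&0\\-t&1\end{pmatrix}.
\end{equation}
An element with hyperbolic image is pseudo-Anosov, and its dilatation is the spectral radius of that image. This holds on punctured surfaces too.

We also use the following inequality \cite[Proposition 3.4]{FM}. For curves $x,y$, a multicurve $Z$, and an integer $k>0$,
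\begin{equation}\label{equation:twist}
\Big|\,i(T_Z^k(x),y)-k\sum_{z\in Z}i(x,z)\,i(z,y)\Big|\leq i(x,y).
\end{equation}
In particular,
\begin{equation}\label{equation:norm}
\|T_Z^k(X),Y\|\leq\|X,Y\|+k\,\|X,Z\|\,\|Z,Y\|.
\end{equation}

\begin{proof}[Proof of Proposition~\ref{proposition:upper}]
If $g>2n$, cut $S$ along separating curves into a chain of subsurfaces
\[ R_1,\ H_1,\ R_2,\ \dots,\ H_{m-1},\ R_m, \]
where each $H_j$ is a torus with two boundary components and each $R_j$ has genus between $n$ and $2n$. This is possible because $g+1$ is a sum of integers between $n+1$ and $2n+1$. If $g\leq2n$, take $m=1$ and $R_1=S$.

By change of coordinates, each $R_j$ contains the image $(c_j,d_j)$ of $(c,d)$ under a mapping class. Put $A=\bigcup c_j$ and $B=\bigcup d_j$. Then $T_AT_B^{-1}\in N$.

\medskip
\noindent\textbf{Step 1: a pants decomposition.}
Let $r=i(c,d)\leq n$. Starting from $d_j$, add the $r$ arcs of $c_j-d_j$ one at a time. Take regular neighborhoods $U_0\subset\dots\subset U_r$ of the resulting graphs, each in the interior of the next. The boundary of $U_t$ meets $c_j$ in $2(r-t)$ points, and these boundaries cut $U_r$ into annuli and pairs of pants.

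Collect the isotopy classes of the essential components of these boundaries, for all $j$. Add the boundary curves of each $H_j$, and two curves $u_j,v_j$ that cut $H_j$ into two pairs of pants, each containing one component of $\partial H_j$. Extend the result to a pants decomposition $E_0$ of $S$. Any curve added in this last step can be isotoped off each $U_r$. Hence
\[ B\subset E_0\qquad\text{and}\qquad i(c_j,E_0)\leq n(n+1). \]

\medskip
\noindent\textbf{Step 2: a transverse multicurve.}
Put $A$ in minimal position with $E_0$, and thicken each curve of $E_0$ to an annulus, which $A$ crosses in vertical arcs. In each complementary pair of pants draw three disjoint arcs, the \emph{seams}, one joining each two boundary circles. We can do this so that each arc of $A$ in the pair of pants crosses the union of the seams at most once.

Each annulus now has two endpoints of seams on each side. There are two ways to match the endpoints on one side with those on the other. Either matching is realized by two disjoint arcs, each crossing every vertical arc at most twice. Any choice of matchings gives a union $Y$ of disjoint simple closed curves. It forms no bigon with $E_0$, and
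\[ i(e,Y)=2\ \text{ for } e\in E_0,\qquad i(c_j,Y)\leq5n(n+1). \]

In $H_j$, each of the two pairs of pants has a seam from $u_j$ to $v_j$. Choose the matchings at $u_j$ and at $v_j$ so that these two seams are not joined to each other. Then a strand of $Y$ entering $H_j$ leaves through the same boundary component, and no component of $Y$ is contained in $H_j$. So each component of $Y$ meets exactly one $R_j$.

Choose the remaining matchings to minimize the number of components of $Y$. The two strands in any annulus inside $R_j$ then lie on the same component, since otherwise changing the matching would merge two components. The same holds for the annuli along $\partial R_j$, by our choices in the tori. Any two seams in a pair of pants end on a common boundary circle, and $R_j$ is connected. It follows that exactly one component $y_j$ of $Y$ meets $R_j$.

In particular $i(y_j,d_j)=2$, and $y_j$ misses $c_l$ and $d_l$ for $l\neq j$. There are at most $6n+1$ curves of $E_0$ in $R_j$, counting its boundary, so $i(y_j,E_0)\leq12n+6$. Put $w=8n^2$. We have shown that for any two of $A,B,E_0,Y$, the row and column sums of the intersection matrix are at most $w$.

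\medskip
\noindent\textbf{Step 3: the mapping class.}
Let $E=T_Y(E_0)$. By (\ref{equation:twist}), every $e\in E$ satisfies
\[ i(e,B)=4\qquad\text{and}\qquad i(e,A)\leq3w. \]
Put $k=2w$, and consider the pants decompositions $P=T_A^k(E)$ and $Q=T_B^k(E)$. Every curve of $P$ meets $A$ at most $3w$ times. Since $i(c_j,d_j)\geq1$, inequality (\ref{equation:twist}) shows that every curve of $Q$ meets $A$ at least $4k-3w=5w$ times. So $P$ and $Q$ have no common curve. A curve disjoint from a pants decomposition belongs to it, and therefore $P\cup Q$ fills.

Let
\[ f=T_PT_Q^{-1}=\big(T_A^kT_ET_A^{-k}\big)\big(T_B^kT_E^{-1}T_B^{-k}\big). \]
As $T_A=T_B$ modulo $N$, we have $f\in N$. By (\ref{equation:thurston}), $f$ is pseudo-Anosov and $\lambda(f)<2+\|P,Q\|^2$.

It remains to estimate this norm using (\ref{equation:norm}). Both $\|E,A\|$ and $\|E,B\|$ are at most $2w^2$. Hence $\|Q,E\|\leq8w^5$ and $\|Q,A\|\leq5w^4$, and
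\[ \|P,Q\|\leq\|E,Q\|+k\,\|E,A\|\,\|A,Q\|\leq28w^7. \]
Since $32\leq w\leq n^5$, we get $\lambda(f)\leq w^{16}\leq n^{80}$.
\end{proof}

This completes the proof of Theorem~\ref{theorem:main}.

\section{Sequences of normal subgroups}

\begin{proof}[Proof of Theorem~\ref{theorem:universal}]
Fix an integer $n\geq\max\{\Lambda,10\}^{50}$. Up to the action of $\Mod(\Sigma_n)$, there are finitely many pairs of curves $(c,d)$ in $\Sigma_n$ with $1\leq i(c,d)\leq n$. Let $H_1,\dots,H_r$ be the normal closures in $\Mod(\Sigma_n)$ of the corresponding elements $T_cT_d^{-1}$. If $g>n$ and $\lambda(f)\leq\Lambda$, then Theorem~\ref{theorem:local} shows that the normal closure of $f$ contains some $H_t$. It suffices to prove that $\bigcap H_t$ is nontrivial.

Let $\pi=\pi_1(S_n)$. Collapsing $\partial\Sigma_n$ to a base point gives a homomorphism $\Mod(\Sigma_n)\to\Aut(\pi)$. Its kernel is central, generated by the boundary twist, and its image contains the group of inner automorphisms, which we identify with $\pi$; see \cite{FM}. The image $\bar H_t$ of $H_t$ is nontrivial. Since $\pi$ has trivial centralizer in $\Aut(\pi)$, we have $\bar H_t\cap\pi\supset[\bar H_t,\pi]\neq1$.

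Centralizers of nontrivial elements of $\pi$ are cyclic, and no nontrivial normal subgroup of $\pi$ is cyclic. So two nontrivial normal subgroups of $\pi$ never commute, and any finite number of them have nonabelian intersection. Choose two noncommuting elements of $\bigcap\bar H_t$, and let $h$ be the commutator of their lifts to $\Mod(\Sigma_n)$. It is nontrivial and does not depend on the lifts, so it lies in every $H_t$.

For the converse, a nontrivial $h\in\Mod(\Sigma_n)$ moves some curve in $\Sigma_{n+1}$. Applying (\ref{equation:commutator}) and (\ref{equation:move}) in $\Sigma_{n+1}$, we find intersecting curves $c,d$ there with $T_cT_d^{-1}$ in the normal closure of $h$. The size of this pair in $S_g$ is bounded independently of $g$, and Proposition~\ref{proposition:upper} applies.
\end{proof}

It is asked in \cite[Question 1.3]{FLM} whether $L(\N_k(S_g))$ converges as $g\to\infty$. We do not settle this, but we can bound the oscillation uniformly in $k$.

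\begin{corollary}
For every $k\geq1$,
\[ \limsup_{g\to\infty}L(\N_k(S_g))\leq28000\,\liminf_{g\to\infty}L(\N_k(S_g)). \]
\end{corollary}

\begin{proof}
Let $t$ exceed the lower limit, and put $n=\lfloor e^{350t}\rfloor$. By Theorem~\ref{theorem:main} and the finiteness used above, there is one pair $(c,d)$ in $\Sigma_n$ with $1\leq i(c,d)\leq n$ and $T_cT_d^{-1}\in\N_k(S_g)$ for infinitely many $g$. Membership in $\N_k$ survives collapsing handles outside the support \cite[Lemma 4.3]{FLM}, so the same holds for all $g>n$. For these $g$, Proposition~\ref{proposition:upper} gives $L(\N_k(S_g))\leq80\log n\leq28000\,t$.
\end{proof}

\section{Brunnian subgroups}

In this section $S=S_{g,p}$, and curves are required to be nonperipheral.

\subsection{Filling punctures and geometric intersection numbers}

To prove Proposition~\ref{proposition:cube} we label the points of $c\cap d$ by homology classes, as is done in Heegaard Floer theory \cite{OS}. Labels that record winding around punctures also appear in Bigelow's work \cite{Bi}. We then count the labels with the following elementary lemma, of a kind familiar from rank estimates for multigraded complexes; compare \cite{BD}.

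\begin{lemma}\label{lemma:cube}
Let $\epsilon_1,\dots,\epsilon_r$ be linearly independent vectors in a real vector space, and let $\Omega$ be a nonempty finite subset. Suppose that for every $v\in\Omega$ and every $t$, the line $v+\R\epsilon_t$ contains a second point of $\Omega$. Then $|\Omega|\geq2^r$.
\end{lemma}

\begin{proof}
We use induction on $r$, the case $r=0$ being trivial. At least two cosets of the span of $\epsilon_1,\dots,\epsilon_{r-1}$ meet $\Omega$. The part of $\Omega$ in each of them satisfies the hypothesis for these $r-1$ vectors.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{proposition:cube}]
We may assume $k\geq4$. Realize $c$ and $d$ as geodesics in a complete hyperbolic metric on $S$, and let
\[ V=H_1(S;\R)/\langle[c],[d]\rangle. \]
Fix $u_0\in c\cap d$. For $u\in c\cap d$, let $\omega(u)\in V$ be the class of a loop that runs from $u_0$ to $u$ along $c$ and returns along $d$. This does not depend on the paths. Moreover, $\omega(v)-\omega(u)$ is the class of any loop that runs from $u$ to $v$ along $c$ and returns along $d$.

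Let $\epsilon_x\in V$ be the class of a small loop around the puncture $x$. In $H_1(S;\R)$, the only relation among the puncture loops is that their sum vanishes. So among the $k$ given punctures there are $k-3$ whose classes $\epsilon_x$ are independent in $V$. By Lemma~\ref{lemma:cube}, applied to $\Omega=\omega(c\cap d)$, it suffices to prove the following.

\medskip
\noindent\textbf{Claim.} For each such puncture $x$ and each $u\in c\cap d$, there is a point $v\in c\cap d$ such that $\omega(v)-\omega(u)$ is a nonzero multiple of $\epsilon_x$.
\medskip

Let $S'=S\cup\{x\}$. Neither $c$ nor $d$ bounds a disk in $S'$, so their lifts to the universal cover of $S'$ are properly embedded lines in a plane. Let $\tilde c$ and $\tilde d$ be the lifts through a point $\tilde u$ above $u$.

These two lines meet at a second point. Indeed, by the bigon criterion, $d$ can be moved off $c$ in $S'$ by a sequence of pushes across bigons. Each push deletes two intersection points and is stationary near the others. Lift this isotopy. The bigon that deletes $u$ lifts to a bigon with one vertex at $\tilde u$. Its other vertex has not moved so far, so it lies on both of the original lines.

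We may thus choose a point $\tilde v\in\tilde c\cap\tilde d$ adjacent to $\tilde u$ along $\tilde d$. Let $v$ be its image in $S$. The arcs of $\tilde c$ and $\tilde d$ from $\tilde u$ to $\tilde v$ form a Jordan curve. Let $m$ be the number of preimages of $x$ in the disk that it bounds. Then
\[ \omega(v)-\omega(u)=\pm m\,\epsilon_x. \]
If $m=0$, the Jordan curve projects to a loop that is null-homotopic in $S$. That loop lifts to a geodesic bigon in the hyperbolic plane, which is impossible. So $m>0$, and the claim follows.
\end{proof}

\subsection{Bounds for $L(\Brun(S))$}

\begin{proof}[Proof of Theorem~\ref{theorem:brunnian}]
\textbf{Lower bounds.}
Let $f\in\Brun(S)$ be pseudo-Anosov and let $c$ be a curve. The curves $c$ and $f(c)$ are distinct, and they become isotopic when any puncture is filled in. If they were disjoint, then each puncture would be the only puncture in an annulus bounded by $c\cup f(c)$. There are at most two such annuli, so $i(c,f(c))>0$. Proposition~\ref{proposition:cube} now gives
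\[ i(c,f(c))\geq2^{p-3}. \]
According to \cite[Proposition 6.1]{FLM}, a pseudo-Anosov element of $\Mod(S_{g,p})$ with $i(c,f(c))\geq n\geq5$ for all curves $c$ has $\lambda(f)>n/4$. Hence $\lambda(f)>2^{p-5}$.

By the Birman exact sequence, $f$ pushes one puncture along a loop $\gamma$ in $S_{g,p-1}$. This loop fills because $f$ is pseudo-Anosov, so an Euler characteristic count shows that its self-intersection number satisfies $i(\gamma)\geq2g-1$. For $g\geq2$, Dowdall \cite{Do} proved that pushing along a filling loop has dilatation at least $(i(\gamma)+1)^{1/5}$. Thus we also have $\lambda(f)\geq(2g)^{1/5}$ for $g\geq2$. These two lower bounds, together with the upper bound below, give the last assertion of the theorem.

\medskip
\noindent\textbf{Upper bound.}
We build a curve $a$ and a multicurve $B$ that fill $S$, but can be made disjoint once any puncture is filled in. The pattern is that of the Chinese rings puzzle; compare \cite{PS}. We start on the closed surface $S_g$ with a multicurve $B$ and an arc $\alpha_1$ that crosses each component of $B$ twice, and we add punctures as we go.

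For $g\geq1$, take a sphere with $2g$ holes $b_1^-,b_1^+,\dots,b_g^-,b_g^+$. Join consecutive holes by disjoint arcs, and attach a short arc with a free end to each of the first and last holes. Glue $b_j^-$ to $b_j^+$, matching the endpoints so that the arc between these two holes does not close up. The holes give $B$, and the arcs join to form $\alpha_1$. The complement of $\alpha_1\cup B$ is a disk. Put $r=p$.

For $g=0$, let $B$ bound a disk with two punctures. Let $\alpha_1$ cross this disk between the punctures and have both endpoints outside it. Put $r=p-2$.

Place punctures $x_0$ and $x_1$ at the ends of $\alpha_1$. Suppose an arc $\alpha_j$ from $x_0$ to $x_j$ has been defined. Let $U_j$ be a thin disk neighborhood of $\alpha_j$, inside $U_{j-1}$ if $j>1$, that contains no other puncture placed so far. The multicurve $B$ crosses $U_j$ in parallel arcs separating $x_0$ from $x_j$. If $j<r-1$, place a puncture $x_{j+1}$ in $U_j$ next to $x_0$. Let $\alpha_{j+1}\subset U_j$ run from $x_0$ alongside $\alpha_j$, turn around $x_j$, and run back to $x_{j+1}$. Finally, put $a=\partial U_{r-1}$. There are now $p$ punctures, and $a$ crosses each component of $B$ exactly $2^r$ times.

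Each doubling of the arc adds some complementary rectangles and one bigon, which contains $x_j$. The two ends of the arc always lie in one complementary disk, which contains no other puncture. Passing from $\alpha_{r-1}$ to $a$ adds rectangles and two bigons, containing $x_0$ and $x_{r-1}$. It turns the disk that held the two ends into an unpunctured polygon with at least four sides. So every component of the complement of $a\cup B$ is a disk with at most one puncture, and none is an unpunctured bigon. It follows that the curves are essential, are in minimal position, and fill.

Now fill in a puncture. If it is $x_j$ with $j\geq1$, then the remaining punctures in $U_j$ all lie at the end containing $x_0$. We can slide $B$ off the other end of $U_j$, and so off $a$. If it is $x_0$, then $a$ becomes peripheral. If $g=0$ and it is one of the two initial punctures, then $B$ becomes peripheral. In every case $T_a$ and $T_B$ commute after filling. Therefore $f=[T_a,T_B]$ is Brunnian.

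Under (\ref{equation:thurston}), $f$ has trace $2+t^4$, where $t=\|a,B\|$. Here $t^2=g\,4^p$ for $g\geq1$ and $t^2=4^{p-2}$ for $g=0$. So $f$ is pseudo-Anosov, and
\[ \lambda(f)<2+t^4\leq(g+1)^2\,16^p.\qedhere \]
\end{proof}

\noindent\textbf{Remark.} For $g=0$, the curves $a$ and $B$ satisfy the hypothesis of Proposition~\ref{proposition:cube} with $k=p$, and $i(a,B)=2^{k-2}$. This is the sharpness claimed in the introduction.

\medskip
Theorem~\ref{theorem:brunnian} places the exponential growth rate of the least Brunnian dilatation between $2$ and $16$. We have not determined it, but we expect the examples above to give the correct value.

\begin{conjecture}
For each fixed $g$, we have $L(\Brun(S_{g,p}))/p\to\log16$ as $p\to\infty$.
\end{conjecture}

\begin{thebibliography}{FLM}
\small

\bibitem[ALM]{ALM} I.~Agol, C.~J. Leininger, and D.~Margalit. Pseudo-Anosov stretch factors and homology of mapping tori. \emph{J. London Math. Soc.} 93 (2016), 664--682.

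\bibitem[Bi]{Bi} S.~Bigelow. Braid groups are linear. \emph{J. Amer. Math. Soc.} 14 (2001), 471--486.

\bibitem[BD]{BD} A.~Boocher and J.~W. DeVries. On the rank of multigraded differential modules. Preprint.

\bibitem[BM]{BM} T.~Brendle and D.~Margalit. Normal subgroups of mapping class groups and the metaconjecture of Ivanov. \emph{J. Amer. Math. Soc.} 32 (2019), 1009--1070.

\bibitem[CP]{CP} T.~Church and A.~Putman. Generating the Johnson filtration. \emph{Geom. Topol.} 19 (2015), 2217--2255.

\bibitem[Do]{Do} S.~Dowdall. Dilatation versus self-intersection number for point-pushing pseudo-Anosov homeomorphisms. \emph{J. Topol.} 4 (2011), 942--984.

\bibitem[FLM]{FLM} B.~Farb, C.~J. Leininger, and D.~Margalit. The lower central series and pseudo-Anosov dilatations. \emph{Amer. J. Math.} 130 (2008), 799--827.

\bibitem[FM]{FM} B.~Farb and D.~Margalit. \emph{A primer on mapping class groups}. Princeton University Press, 2012.

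\bibitem[LM]{LM} J.~Lanier and D.~Margalit. Normal generators for mapping class groups are abundant. \emph{Comment. Math. Helv.} 97 (2022), 1--59.

\bibitem[Lo]{Lo} M.~Loving. Least dilatation of pure surface braids. \emph{Algebr. Geom. Topol.} 19 (2019), 941--964.

\bibitem[MP]{MP} J.~Malestein and A.~Putman. Pseudo-Anosov dilatations and the Johnson filtration. \emph{Groups Geom. Dyn.} 10 (2016), 771--793.

\bibitem[OS]{OS} P.~Ozsv\'ath and Z.~Szab\'o. Holomorphic disks and topological invariants for closed three-manifolds. \emph{Ann. of Math.} 159 (2004), 1027--1158.

\bibitem[Pe]{Pe} R.~C. Penner. Bounds on least dilatations. \emph{Proc. Amer. Math. Soc.} 113 (1991), 443--450.

\bibitem[PS]{PS} J.~H. Przytycki and A.~S. Sikora. Topological insights from the Chinese rings. \emph{Proc. Amer. Math. Soc.} 130 (2002), 893--902.

\bibitem[Th]{Th} W.~P. Thurston. On the geometry and dynamics of diffeomorphisms of surfaces. \emph{Bull. Amer. Math. Soc.} 19 (1988), 417--431.

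\bibitem[Wh]{Wh} K.~Whittlesey. Normal all pseudo-Anosov subgroups of mapping class groups. \emph{Geom. Topol.} 4 (2000), 293--307.

\bibitem[Wo]{Wo} S.~Wolpert. The length spectra as moduli for compact Riemann surfaces. \emph{Ann. of Math.} 109 (1979), 323--351.

\end{thebibliography}
\end{document}
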